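\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}

\title{\bf Stability for Intersecting Families in\\ Finite Classical Groups and Polar Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A family of linear maps is \emph{$t$-intersecting} if any two of its members agree on a subspace of dimension $t$. The largest such families are known in general linear groups of large dimension. We determine them in the symplectic, unitary and special orthogonal groups of dimension $n$, over every finite field and for all $t\le cn$, where $c>0$ is an absolute constant. They are cosets of pointwise stabilizers of subspaces, apart from a further construction in symplectic groups of characteristic two. We also show that these families are stable, with the best possible constant, and we prove the same results for the generators of finite classical polar spaces. The proof uses a level inequality of Evra, Kindler and Lifshitz as its isoperimetric ingredient, and ends with a count of derangements as in the stability argument of Ellis and Lindzey.
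\end{abstract}

\section{Introduction}

Let $V$ be a vector space of dimension $n$ over $\Fq$ and let $G\le \GL(V)$. A family $\cF\subseteq G$ is \emph{$t$-intersecting} if $\dim\ker(a-b)\ge t$ for all $a,b\in\cF$. The obvious examples are the cosets of $G_W$, the pointwise stabilizer of a $t$-dimensional subspace $W$. In the general linear group they are extremal, by work of Ernst and Schmidt and of Ellis, Kindler and Lifshitz.

\begin{theorem}\label{thm:gl}
\emph{\cite{EllisKL,ErnstS}} Fix $q$ and $t$, and let $n$ be sufficiently large. Every $t$-intersecting family in $\GL_n(q)$ has at most $\prod_{i=t}^{n-1}(q^n-q^i)$ members. The bound is attained only by the cosets of pointwise stabilizers of $t$-dimensional subspaces and by their transposes.
\end{theorem}

Kelman, Lindzey and Sheinfeld~\cite{KelmanLS} have since strengthened this theorem and treated other dense sets of matrices, such as $\mathrm{SL}_n(q)$. The remaining classical groups contain only $q^{n^2/2+O(n)}$ of the $q^{n^2}$ matrices. To our knowledge, the problem has been open for these groups in large dimension, even for $t=1$.

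In this paper, a \emph{classical group} is a group $G$ such that
\[
G=\Sp(V),\qquad \mathrm{SU}(V)\le G\le \mathrm{U}(V),\qquad\text{or}\qquad \Omega(V)\le G\le \SO(V).
\]
The underlying bilinear or Hermitian form is nondegenerate, and $q$ is a square in the unitary case. In every characteristic, $\SO(V)=\SO(Q)$ denotes the group of isometries $a$ of the quadratic form $Q$ for which $a-1$ has even rank. On this group $\dim\ker(a-b)\equiv n \pmod 2$, so in the orthogonal case we lose nothing by assuming that $t\equiv n\pmod 2$ and $t\ge2$.

The \emph{canonical families} of $G$ are the cosets of the following subgroups.
\begin{enumerate}
\item $G_W$ with $\dim W=t$, if $G$ is symplectic or unitary.
\item $G_W$ with $\dim W=t-1$, if $G$ is orthogonal.
\item In addition, if $G$ is symplectic and both $q$ and $t$ are even, $\SO(Q)_W$ with $\dim W=t-1$, where $Q$ is any quadratic form that polarizes to the symplectic form.
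\end{enumerate}
The last two kinds are $t$-intersecting by parity. Put
\[
\delta_e:=\prod_{i\ge0}\bigl(1+q^{-i-e}\bigr)^{-1}.
\]
Our main result says that the canonical families are extremal and stable.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that the following holds for all $q$ and $1\le t\le cn$. Let $G$ be a classical group of dimension $n$, and let $M$ be the largest size of a canonical family of $G$. Put $\delta=\delta_{1/2}$ if $G$ is unitary and $\delta=\delta_1$ otherwise. Then every $t$-intersecting family $\cF\subseteq G$ with
\[
|\cF|>(1-\delta+q^{-n/4})M
\]
is contained in a canonical family. In particular, every $t$-intersecting family of maximum size is canonical. Moreover, some $t$-intersecting family of size at least $(1-\delta-q^{-n/4})M$ is contained in no canonical family.
\end{theorem}

For example, if $q$ or $t$ is odd, then a $t$-intersecting family in $\Sp_n(q)$ has at most $|\Sp_n(q)|/\prod_{i=0}^{t-1}(q^{n-i}-q^i)$ members. Equality holds exactly for the cosets of $G_W$ with $W$ totally isotropic. This bound is false for even $q$ and $t=2$, where a family of the third kind is larger.

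We obtain Theorem~\ref{thm:main} together with a geometric counterpart. A \emph{polar space} of rank $n$ is a space $E$ over $\Fq$ with a nonsingular form of one of the following types, each of which has a parameter $e$.
\begin{center}\small
\begin{tabular}{c|cccccc}
 & hyperbolic & Hermitian & symplectic & parabolic & Hermitian & elliptic\\ \hline
$\dim E$ & $2n$ & $2n$ & $2n$ & $2n+1$ & $2n+1$ & $2n+2$\\
$e$ & $0$ & $1/2$ & $1$ & $1$ & $3/2$ & $2$
\end{tabular}
\end{center}
For even $q$, the symplectic and parabolic geometries are isomorphic and we identify them. We call a subspace \emph{isotropic} if the form vanishes on it; for quadrics this means totally singular. The \emph{generators} are the isotropic subspaces of dimension $n$. A family of generators is \emph{$t$-intersecting} if any two of its members meet in dimension at least $t$.

Let $\cX$ be the set of all generators, except that in a hyperbolic space $\cX$ is one of the two classes of generators. In that case we again assume that $t\equiv n\pmod2$ and $t\ge2$. The \emph{canonical families} of $\cX$ are the following.
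\begin{enumerate}
\item The generators through an isotropic $t$-space, if $E$ is not hyperbolic.
\item The members of $\cX$ through an isotropic $(t-1)$-space, if $E$ is hyperbolic.
\item In addition, if $E$ is parabolic and $t\equiv n\pmod 2$, the generators in one class of a hyperbolic hyperplane that contain an isotropic $(t-1)$-space of that hyperplane.
\end{enumerate}

\begin{theorem}\label{thm:polar}
Theorem~\ref{thm:main} holds with $\cX$ in place of $G$, for every polar space of rank $n$. Here $\delta=\delta_e$ if $e>0$, and $\delta=\delta_1$ if $e=0$.
\end{theorem}

The study of intersecting families of generators goes back to Stanton~\cite{Stanton}. For $t=1$, Pepe, Storme and Vanhove~\cite{PepeSV} classified the largest families outside the Hermitian spaces of dimension $2n$ with $n$ odd. Ihringer and Metsch~\cite{IhringerM} took up the problem for general $t$ and solved it when $n-t$ is at most a constant multiple of $\sqrt n$. Theorem~\ref{thm:polar} solves it on a linear range at the other end.

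The constant $c$ that we obtain is very small, and we do not determine the best one. Some such restriction is necessary. For $t=n/4+O(1)$, the members of $\cX$ that meet a fixed generator in dimension at least $(n+t)/2$ form a $t$-intersecting family of size $q^{39n^2/128+O(n)}$, whereas the canonical families have size $q^{36n^2/128+O(n)}$. By averaging over the fixed generator and using Proposition~\ref{prop:group} below, the same happens in the groups.

Our first and last steps follow those that Ellis~\cite{Ellis12} used for permutations and Lindzey~\cite{Lindzey} used for perfect matchings. A trace bound shows that the eigenvalues of a derangement graph decay quickly. An isoperimetric inequality and a cross-intersection estimate for restrictions then give a key lemma, which places almost all of a large family in one canonical family. Finally, a count of derangements excludes the remaining members, and this is how $\delta$ comes to play the role of the constant $1/\sqrt{\mathrm e}$ in~\cite{Lindzey}.

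The isoperimetric step in those papers uses McDiarmid's bound and the fact that nearby matchings share most of their edges. Adjacent generators share only about $1/q$ of their points, so we use the level inequality of Evra, Kindler and Lifshitz~\cite{EvraKL} instead. We reach its setting in three steps: a classical group is dense in a set of generators, a constant proportion of these generators are described by symmetric, alternating or Hermitian matrices, and each of those spaces is a quotient of the space of all matrices. Passing to a dense subset of an abelian group is also the approach of~\cite{EllisKL,KelmanLS}. The decomposition of a family into pseudorandom pieces comes from the spread approximations of Kupavskii and Zakharov~\cite{KupavskiiZ}, and the use of level inequalities on such pieces from Keller, Lifshitz, Minzer and Sheinfeld~\cite{KellerLMS}.

\section{Geometric and Algebraic Preliminaries}\label{sec:prelim}

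Throughout, $n$ exceeds a sufficiently large absolute constant and $t\le n/10^9$. Both conditions follow from $1\le t\le cn$ when $c$ is small. All implied constants are absolute. For the standard facts in this section, see~\cite[Sections 9.4 and 9.5]{BCN} and~\cite{Taylor}.

When $q$ is even, factoring out the nucleus identifies a parabolic space with a symplectic one. Under this identification, the hyperbolic hyperplanes become the hyperbolic quadratic forms that polarize to the symplectic form. We take perpendicular subspaces inside such a space in the symplectic model.

Let $\cL$ be the set of all generators of $E$, including both classes if $E$ is hyperbolic. Two generators are \emph{opposite} if they meet trivially. The number of generators, and the number opposite to a given one, are
\[
g_n:=\prod_{i=0}^{n-1}(q^{i+e}+1)\qquad\text{and}\qquad h_n:=\prod_{i=0}^{n-1}q^{i+e}.
\]
Note that $h_n\le g_n\le 5h_n$. For $\cF\subseteq\cL$ and an isotropic subspace $U$, the \emph{restriction} of $\cF$ to $U$ is $\cF_U:=\{L\in\cF:U\subseteq L\}$. The space $U^\perp/U$ has the same type as $E$, so $|\cL_U|=g_{n-\dim U}$. We often use the estimates
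\begin{equation}\label{eq:ratios}
g_{m-1}/g_m\le q^{1-m}\qquad\text{and}\qquad g_n/g_{n-s}\le 5q^{s(n+1)}.
\end{equation}

In a hyperbolic space, $L$ and $L'$ are in the same class if and only if $\dim(L\cap L')\equiv n\pmod 2$. The reflection $\sigma$ in a nonsingular vector $z$ has fixed space $z^\perp$ and exchanges the classes. Since $L'$ and $\sigma L'$ share a hyperplane, the dimensions of $L\cap L'$ and $L\cap\sigma L'$ differ by exactly one.

Call a polar space \emph{basic} if it is hyperbolic, Hermitian of even dimension, or symplectic with $q$ odd. In a basic space of rank $m$, the set of generators opposite to a fixed generator is a \emph{chart}. In suitable coordinates the fixed generator is $0\oplus\Fq^m$, and the chart consists of the subspaces $\{(x,Ax):x\in\Fq^m\}$ with $A\in\cM$. Here $\cM$ is the additive group of alternating, Hermitian or symmetric $m\times m$ matrices, respectively. Two members of the chart are opposite exactly when their matrices have nonsingular difference.

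The proportion of nonsingular matrices in $\cM$ is $\prod_{i=1}^m(1+(-1)^iq^{-i/2})$ in the Hermitian case. It is $\prod_{i=1}^{\lceil m/2\rceil}(1-q^{1-2i})$ in the symmetric case, and also in the alternating case if $m$ is even. Each of these products exceeds $2/5$.

After scaling its form, every polar space $E$ is a subspace of a basic space $\hat E$ in which $E^\perp$ is anisotropic. If $E$ is basic, then $\hat E=E$. A Hermitian space of odd dimension has codimension one in a Hermitian space. Parabolic and elliptic spaces have codimension one and two in hyperbolic spaces. We mark the objects belonging to $\hat E$ with a hat. The codimension of $E$ is $\hat n-n$, and $\hat n+\hat e=n+e$, so that
\begin{equation}\label{eq:samedensity}
\hat g_{\hat n-s}/\hat g_{\hat n}=g_{n-s}/g_n .
\end{equation}

\begin{proposition}\label{prop:lift}
The map $\hat L\mapsto \hat L\cap E$ takes $\hat\cX$ onto $\cX$, and its fibers have equal size. If $E$ is parabolic, then it is a bijection. If moreover $t\equiv n\pmod2$, then $\dim(L\cap L')\ge t$ if and only if $\dim(\hat L\cap\hat L')\ge t+1$, and the canonical families of $\cX$ correspond to the families $\hat\cX_U$ with $\dim U=t$.
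\end{proposition}
\begin{proof}
The isotropic subspace $\hat L\cap E$ has dimension at least $n$, so it is a generator. The fiber over $L$ is $\hat\cX_L$. Its size is independent of $L$, and equals one in the parabolic case. In that case $\dim(\hat L\cap\hat L')$ exceeds $\dim(L\cap L')$ by zero or one and has the parity of $n+1$, which gives the equivalence.

If $U\subseteq E$, then $\hat\cX_U$ corresponds to $\cX_U$. Otherwise, choose $u\in U\setminus E$. Then $E'=E\cap u^\perp\cong u^\perp/\langle u\rangle$ is a hyperbolic hyperplane of $E$, and $\hat\cX_U$ corresponds to the generators in one class of $E'$ that contain $U\cap E$. Conversely, for every hyperbolic hyperplane $E'$, the plane $E'^\perp$ in $\hat E$ has two singular points $\langle u\rangle$, and these give the two classes.
\end{proof}

We now place the groups in this setting. Give $E=V\oplus V$ the difference of the forms on its two summands. This is a symplectic, Hermitian or hyperbolic space of rank $n$. The graph $\Gamma_a=\{(x,ax):x\in V\}$ of each $a\in G$ is a generator, and $\Gamma_a\cap\Gamma_b\cong\ker(a-b)$. In the orthogonal case, all these graphs lie in one class, which we take as $\cX$. We identify $a$ with $\Gamma_a$.

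\begin{proposition}\label{prop:group}
We have $|G|\ge q^{-4}|\cX|$, and the canonical families of $G$ are the nonempty intersections of $G$ with the canonical families of $\cX$.
\end{proposition}
\begin{proof}
The order formulas give $|\Sp(V)|\ge h_n/2$, $|\mathrm{SU}(V)|\ge h_n/(\sqrt q+1)$ and $|\Omega(V)|\ge h_n/4$. Since $|\cX|\le5h_n$, and $|\cX|\le 5h_n/2$ in the hyperbolic case, the inequality follows.

If $U\subseteq\Gamma_a$, then $U$ is the graph of $a$ on a subspace $W$ of the same dimension, and $G\cap\cX_U=aG_W$. This accounts for the first two kinds. For the third, a quadratic form that polarizes to the form on $V\oplus V$ can be written as $Q(x)+Q'(y)$. It vanishes on $\Gamma_a$ exactly when $Q'\circ a=Q$, and it is then hyperbolic. The other graphs on which it vanishes and which lie in the class of $\Gamma_a$ come from $a\SO(Q)$. Requiring them to contain $U$ leaves $a\SO(Q)_W$.
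\end{proof}

Let us justify the example that follows Theorem~\ref{thm:main}. We count the images of a basis of $W$ under $\Sp(V)$. Once $i$ images are chosen, Witt's theorem allows the next to be any solution of $i$ independent linear equations that lies outside their span. This leaves at least $q^{n-i}-q^i$ choices, with equality at every step exactly when $W$ is isotropic. For $t=2$, the least index of $G_W$ is therefore $(q^n-1)(q^{n-1}-q)$. If $q$ is even, $Q$ is elliptic and $W$ is a singular point, then $\SO(Q)_W$ has the smaller index
\[
q^{n/2}(q^{n/2}-1)\cdot(q^{n/2}+1)(q^{n/2-1}-1)=(q^n-1)(q^{n-1}-q^{n/2}).
\]

We prove Theorems~\ref{thm:main} and~\ref{thm:polar} together, writing $\cY$ for $G$ or $\cX$. If $E$ is parabolic and $t\equiv n\pmod 2$, we use Proposition~\ref{prop:lift} to replace $(E,n,t)$ by $(\hat E,n+1,t+1)$. This does not change $\delta$, and the shift in $n$ is absorbed by our error terms, which are $O(q^{-n/3})$. \emph{From now on we assume that this replacement has been made.} Put
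\[
s:=t-1\ \text{ if $E$ is hyperbolic},\qquad s:=t\ \text{ otherwise}.
\]
The canonical families of $\cY$ are then the nonempty restrictions $\cY_U$ with $\dim U=s$. Let $M_0$ be the common size of the families $\cX_U$. Averaging over $U$ shows that the largest size $M$ of a canonical family of $\cY$ satisfies
\begin{equation}\label{eq:M}
q^{-4}M_0\le M\le M_0 .
\end{equation}

The threshold in our theorems comes from the following family of Hilton--Milner type. For $b\in\cY\setminus\cY_U$, let
\[
\cH_{U,b}:=\{L\in\cY_U:\dim(L\cap b)\ge t\}\cup\{b\}.
\]
This family is $t$-intersecting. We shall see that, for a suitable $b$, it contains a proportion $1-\delta+O(q^{-n/3})$ of $\cY_U$. Note that $\delta>2/5$ and $1-\delta\ge 1/(q^2+1)\ge q^{-3}$.

\section{The Derangement Graph and the Trace Bound}

The \emph{derangement graph} of a polar space has vertex set $\cL$, with opposite generators adjacent. Its spectrum is well known.

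\begin{theorem}\label{thm:eigs}
\emph{\cite{Stanton,Vanhove}} In rank $m$, the eigenvalues of the derangement graph on the eigenspaces $V_0,\dots,V_m$ of the dual polar scheme are $(-1)^jq^{-j(m-j+e)}h_m$ for $0\le j\le m$. The space $V_0$ consists of the constants. If $e=0$, then $V_0\oplus V_m$ is spanned by the indicators of the two classes.
\end{theorem}

We need to compare families that lie in two different restrictions $\cL_U$ and $\cL_{U'}$. We do this by projecting both into one smaller derangement graph. Say that a probability measure $\mu$ on $\cL_U$ is \emph{$(R,\Lambda)$-spread over $U$} if
\[
\mu(\cL_W)\le\min\{R^j,\Lambda\}\,\frac{|\cL_W|}{|\cL_U|}
\]
for every $j\ge1$ and every isotropic $W\supseteq U$ with $\dim W=\dim U+j$.

\begin{lemma}\label{lem:proj}
Let $U,U'$ be isotropic subspaces of dimension at most $n/10^4$, and put $T=U\cap U'$. Let $\mu,\mu'$ be $(R,\Lambda)$-spread over $U,U'$ respectively, where $R\le q^{n/10}$. Call $L\in\cL_U$ generic if $L\cap U'=T$, and call $L'\in\cL_{U'}$ generic if $L'\cap U=T$. There are maps $\pi,\pi'$ from the generic members of $\cL_U,\cL_{U'}$ to the generators of a polar space of the same type and of rank $m\ge n-\dim U-\dim U'$, with the following properties.
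\begin{enumerate}
\item For generic $L,L'$, we have $\dim(\pi L\cap\pi'L')=\dim(L\cap L')-\dim T$.
\item Under each of $\mu,\mu'$, the nongeneric generators have measure at most $q^{-n/2}$.
\item If $\mu,\mu'$ are conditioned on being generic, then their images under $\pi,\pi'$ are $(50R,50\Lambda)$-spread over $0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put
\[
P=(U+U')^\perp,\qquad K=U\cap U'^\perp,\qquad K'=U'\cap U^\perp,\qquad J=K+K',
\]
and let $u,u',k,k',\tau$ be the dimensions of $U,U',K,K',T$. The pairing between $U$ and $U'$ has rank $u-k=u'-k'$. The subspace $J$ is isotropic, and $K\cap K'=T$. In $J^\perp/J$, the subspace $(U+U')/J$ is a sum of $u-k$ hyperbolic planes, and its orthogonal complement is $P/J$. Hence $P/J$ has the same type as $E$, and its rank is
\[
m=n-u-(k'-\tau)=n-u'-(k-\tau).
\]

For generic $L\in\cL_U$, define $\pi L=((L\cap P)+J)/J$. We have $U'\cap L^\perp=U'\cap L=T$, so $L\cap P=L\cap U'^\perp$ has dimension $n-u'+\tau$. Also $L\cap J=K+(L\cap K')=K$. Thus $\pi L$ has dimension $m$ and is a generator of $P/J$. Define $\pi'$ in the same way.

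The natural map $L\cap L'\to\pi L\cap\pi'L'$ has kernel $K\cap K'=T$. To see that it is onto, let $x\in L\cap P$ and $x'\in L'\cap P$ satisfy $x-x'=y+y'$ with $y\in K$ and $y'\in K'$. Then $x-y=x'+y'$ lies in $L\cap L'$. This proves the first property.

A nongeneric $L\in\cL_U$ contains one of the fewer than $q^{u'}$ vectors of $U'\setminus U$. By~(\ref{eq:ratios}), this has probability at most $q^{u'}Rq^{1-n+u}\le q^{-n/2}$. The same holds for $\mu'$, which proves the second property.

Finally, let $W/J$ be an isotropic $j$-space of $P/J$, where $j\ge1$. If $L$ is generic and $\pi L\supseteq W/J$, then $(L\cap W)/K$ is a complement of $J/K$ in $W/K$. There are $q^{j(k'-\tau)}$ such complements. Since $U\cap P=K$, the subspace $U+(L\cap W)$ of $L$ has dimension $u+j$. The measure of these $L$ is therefore at most $\min\{R^j,\Lambda\}$ times
\[
q^{j(k'-\tau)}\frac{g_{n-u-j}}{g_{n-u}}\le 5q^{j(n-u-m)}\frac{h_{n-u-j}}{h_{n-u}}=5\frac{h_{m-j}}{h_m}\le25\frac{g_{m-j}}{g_m}.
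\]
Conditioning costs a factor of at most two. The same argument applies to $\mu'$.
\end{proof}

Call two measures on $\cL_U$ and $\cL_{U'}$ \emph{compatible} if $E$ is not hyperbolic, or if
\[
\dim(L\cap L')\equiv\dim(U\cap U')\pmod 2
\]
for all $L,L'$ in their respective supports. The projections of Lemma~\ref{lem:proj} preserve compatibility.

Suppose that $E$ is hyperbolic, that $U,U'$ are as in Lemma~\ref{lem:proj}, and that each measure is supported on one class. If the measures are not compatible, we can \emph{reflect} the second one in a nonsingular vector of $(U+U')^\perp$. This fixes $U'$, preserves spreadness and makes the measures compatible. It changes each intersection dimension by one.

Our count of derangements is the following.

\begin{lemma}\label{lem:derange}
Let $U,U'$ be isotropic, with $\dim U=s$, $\dim U'\le s$ and $U\not\subseteq U'$. Let $\cA\subseteq\cX_U$ and $\cB\subseteq\cX_{U'}$ satisfy $|\cA|\ge q^{-9}|\cX_U|$ and $|\cB|\ge q^{-9}|\cX_{U'}|$. Then the proportion of pairs $(L,L')\in\cA\times\cB$ with $\dim(L\cap L')<t$ is at least $\delta-O(q^{-n/3})$. If $\dim(U\cap U')=s-1$, then this proportion is $\delta+O(q^{-n/3})$.
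\end{lemma}
\begin{proof}
Put $\tau=\dim(U\cap U')\le s-1$. The uniform measures on $\cA$ and $\cB$ are $(q^{10},q^{10})$-spread. Suppose first that they are compatible. Lemma~\ref{lem:proj} gives two measures in rank $m\ge n-2s$ whose densities with respect to the uniform measure are at most $50q^{10}$. The squared $L^2$-norms of these densities obey the same bound.

By Theorem~\ref{thm:eigs}, every eigenvalue has absolute value at most $q^{-m/2}h_m$, except on $V_0$ and, if $e=0$, on $V_m$. Expanding the densities in eigenvectors, we find that two generators drawn independently from the two measures are opposite with probability
\[
\kappa\,\frac{h_m}{g_m}+O(q^{10-m/2}).
\]
Here $\kappa=1$ if $e>0$, and $\kappa=2$ if $e=0$, by compatibility. In both cases $\kappa h_m/g_m=\delta+O(q^{-m})$. It follows that $\dim(L\cap L')=\tau$ for a proportion $\delta+O(q^{-n/3})$ of the pairs.

If the measures are not compatible, then $E$ is hyperbolic. Reflecting shows that at least this proportion of the pairs have $\dim(L\cap L')\le\tau+1\le s<t$.

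Finally, let $\tau=s-1$. If $E$ is not hyperbolic, then $\tau=t-1$. If it is, then $\tau=t-2$ and all the intersection dimensions have the parity of $t$. In either case the measures are compatible, and $\tau$ is the only possible intersection dimension below $t$.
\end{proof}

Sparser families require finer spectral information, which is easier to obtain on a chart. Consider a basic space of rank $m$, with $m$ even if the space is hyperbolic. Let $B^*$ denote the transpose of a matrix $B$, or its conjugate transpose in the Hermitian case. Define
\[
\Phi:\Fq^{m\times m}\to\cM,\qquad \Phi(B)=
\begin{cases}
B-B^*&\text{in the alternating case},\\
B+B^*&\text{otherwise}.
\end{cases}
\]
This is a surjective homomorphism of additive groups. Let $w(B)=1$ if $\Phi(B)$ is nonsingular, and let $w(B)=0$ otherwise.

Let $\psi$ be the canonical additive character of $\Fq$. The Fourier coefficients of a function $f$ on $\Fq^{m\times m}$ are $\hat f(Z)=\mathbb{E}_B f(B)\overline{\psi(\operatorname{tr}(ZB))}$. The numbers $\hat w(Z)$ are, up to normalization, the eigenvalues of the derangement graph of the chart pulled back along $\Phi$.

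\begin{lemma}[The Trace Bound]\label{lem:trace}
Let $m\ge25$. Then $\hat w(0)\ge2/5$, and $|\hat w(Z)|\le q^{-rm/5}$ for every $Z$ of rank $r\ge1$.
\end{lemma}
\begin{proof}
The coefficient $\hat w(0)$ is the proportion of nonsingular matrices in $\cM$. Since $w$ factors through $\Phi$, its Fourier transform is supported on the annihilator of $\ker\Phi$. This annihilator is $\cM$. Indeed, for $Z\in\cM$ and $B\in\ker\Phi$, the element $\operatorname{tr}(ZB)$ is zero, or has trace zero over $\mathbb F_{\sqrt q}$ in the Hermitian case; and the annihilator has order $|\cM|$.

We have $w(P^*BP)=w(B)$ for invertible $P$, so $\hat w$ is constant on congruence classes. Let $Z\in\cM$ have rank $r$. Each of the at least $q^{r(m-r)}$ subspaces of dimension $r$ is the column space of some matrix congruent to $Z$. A nonsingular form on $\Fq^r$ has at most $q^{r(r+1)/2}$ isometries, because the image of the $i$th basis vector satisfies $i-1$ independent linear equations. Since $|\GL_r(q)|\ge q^{r^2}/4$, the class of $Z$ has size at least
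\[
\tfrac14q^{r(m-r)+r(r-1)/2}\ge\tfrac14q^{r(m-1)/2}.
\]
The trace of the square of the adjacency operator gives $\sum_Z|\hat w(Z)|^2=\mathbb E w^2\le1$. Hence $|\hat w(Z)|\le2q^{-r(m-1)/4}\le q^{-rm/5}$.
\end{proof}

\section{Spread Measures and the Level Inequality}

For a function $f$ on $\Fq^{m\times m}$, let $f^{=r}$ be the part of its Fourier expansion indexed by the matrices of rank $r$. An \emph{$r$-restriction} is a coset of a subgroup
\[
\{B: BV'=0,\ \operatorname{im}B\subseteq W'\},\qquad\text{where }\dim V'+\operatorname{codim}W'=r .
\]
The following form of small-set expansion is our isoperimetric ingredient.

\begin{theorem}[Level Inequality {\cite[Theorem 1.14]{EvraKL}}]\label{thm:level}
Suppose that $f:\Fq^{m\times m}\to\{0,1\}$ has mean at most $\varepsilon$ on every $r$-restriction, and let $\ell\ge4$ be a power of two. Then
\[
\|f^{=r}\|_2^2\le q^{460r^2\ell}\,\mathbb{E}[f]\,\varepsilon^{1-2/\ell}.
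\]
\end{theorem}

Together with the trace bound, it shows that the derangement graph has an edge between the supports of two spread measures.

\begin{lemma}\label{lem:opposite}
Let $\gamma=10^{-7}$. In a basic space of sufficiently large rank $m$, let $\mu$ and $\mu'$ be $(q^{m/100},q^{\gamma m^2/2})$-spread over $0$. If the space is hyperbolic, suppose that $m$ is even and that both measures are supported on the same class. Then some generator in the support of $\mu$ is opposite to some generator in the support of $\mu'$.
\end{lemma}
\begin{proof}
We first find a chart on which both measures are large. Let $L,L'$ lie in the two supports, and put $i=\dim(L\cap L')$. Choose a hyperbolic basis $x_1,\dots,x_m,y_1,\dots,y_m$ with
\[
L=\langle y_1,\dots,y_m\rangle,\qquad L'=\langle y_1,\dots,y_i,x_{i+1},\dots,x_m\rangle .
\]
A generator opposite to $L$ is also opposite to $L'$ exactly when the last $(m-i)\times(m-i)$ principal block of its matrix is nonsingular. In the hyperbolic case $m-i$ is even. So a uniformly random generator is opposite to both with probability at least $\frac15\cdot\frac25>\frac1{13}$. By averaging, some chart $\cC$ has $\mu(\cC)\mu'(\cC)\ge1/13$.

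Next we replace the measures by sets. Put $R=q^{m/100}$, $\Lambda=q^{\gamma m^2/2}$ and $\lambda=26(1+\log_2(26\Lambda))$. For large $m$ we have $10\lambda\le q^{m/1000}$, uniformly in $q$. Every generator has $\mu$-mass at most $\Lambda/g_m$, and those of mass less than $1/(26g_m)$ have total mass at most $1/26$. Splitting the other members of $\cC$ into dyadic ranges, we find a set $\cA\subseteq\cC$ with $\mu(\cA)\ge1/\lambda$ on which the masses differ by a factor of at most two. The uniform measure on $\cA$ is then at most $2\lambda\mu$. Consequently
\[
\alpha:=\frac{|\cA|}{|\cC|}\ge\frac1{2\lambda\Lambda}\ge q^{-\gamma m^2}.
\]

Identify $\cC$ with $\cM$. For a $j$-dimensional subspace $Y$ of $\Fq^m$, put $\cM_Y=\{A\in\cM:AY=0\}$. A coset of $\cM_Y$ has $h_{m-j}$ elements and equals $\cC_W$ for an isotropic $j$-space $W$. The density of $\cA$ in this coset is at most
\begin{equation}\label{eq:global}
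\frac{|\cA|}{h_{m-j}}\cdot2\lambda R^j\frac{g_{m-j}}{g_m}\le10\lambda R^j\alpha .
\end{equation}

Let $f=1_\cA\circ\Phi$, which has mean $\alpha$. Consider an $r$-restriction given by $V'$ and $W'$, where $r\ge1$. Put
\[
Y=V'+\{x:x^*v=0\text{ for all }v\in W'\},
\]
so that $\dim Y\le r$. The subgroup defining the restriction contains every $B$ with $BY=B^*Y=0$. These matrices represent all bilinear (or sesquilinear) forms on $\Fq^m/Y$, so $\Phi$ maps them onto $\cM_Y$. Hence, for a uniformly random $B$ in the restriction, $\Phi(B)$ is uniformly distributed on a union of cosets of $\cM_Y$. By~(\ref{eq:global}), the mean of $f$ on the restriction is at most $q^{rm/50}\alpha$.

We claim that
\begin{equation}\label{eq:levels}
\|f^{=r}\|_2^2\le q^{rm/10}\alpha^2\qquad\text{for all }r\ge1 .
\end{equation}
If $r\ge10\gamma m$, this follows from $\|f\|_2^2=\alpha\le q^{\gamma m^2}\alpha^2$. Otherwise, choose a power of two $\ell$ with $100\gamma m/r\le\ell<200\gamma m/r$. Then $\ell>10$ and $\alpha^{-2/\ell}\le q^{rm/50}$, and Theorem~\ref{thm:level} gives
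\[
\|f^{=r}\|_2^2\le q^{460r^2\ell}\,q^{rm/50}\,\alpha^{2-2/\ell}\le q^{(92000\gamma+1/25)rm}\alpha^2\le q^{rm/10}\alpha^2 .
\]

Construct $\cA'$, $\alpha'$ and $f'$ from $\mu'$ in the same way. By Lemma~\ref{lem:trace}, the Cauchy--Schwarz inequality and~(\ref{eq:levels}),
\begin{align*}
\mathbb{E}_{B,B'}\,w(B-B')f(B)f'(B')
&=\sum_Z\hat w(Z)\overline{\hat f(Z)}\,\widehat{f'}(Z)\\
&\ge\alpha\alpha'\Bigl(\frac25-\sum_{r\ge1}q^{-rm/5}q^{rm/10}\Bigr)>0 .
\end{align*}
Thus some member of $\cA$ is opposite to some member of $\cA'$.
\end{proof}

Now let $E$ be a basic space of rank $n$, and put
\[
R:=q^{n/1000},\qquad \eta:=q^{-n^2/10^8}.
\]
A \emph{piece with base $U$} is a nonempty family $\cA\subseteq\cL_U$ such that $\dim U\le n/10^4$ and the uniform measure on $\cA$ is $(R,1/\eta)$-spread over $U$. If $E$ is hyperbolic, we also require $\cA$ to lie in one class. Our cross-intersection estimate says that two pieces always realize the smallest intersection that their bases and parity allow.

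\begin{lemma}\label{lem:cross}
Let $\cA,\cA'$ be pieces, possibly equal, with bases $U,U'$, and let $k\ge\dim(U\cap U')$. If $E$ is hyperbolic, suppose that $\dim(L\cap L')\equiv k\pmod2$ for $L\in\cA$ and $L'\in\cA'$. Then $\dim(L\cap L')\le k$ for some $L\in\cA$ and $L'\in\cA'$.
\end{lemma}
\begin{proof}
Suppose first that the uniform measures on the pieces are compatible. Lemma~\ref{lem:proj} gives compatible $(50R,50/\eta)$-spread measures $\nu,\nu'$ over $0$, in a space of rank $m\ge0.999n$. It suffices to find opposite generators in their supports, since these come from $L,L'$ with $L\cap L'=U\cap U'$. Lemma~\ref{lem:opposite} provides them unless the space is hyperbolic and $m$ is odd.

In that case, by averaging, choose a singular point $p$ such that the generators through $p$ have $\nu$-measure at least $g_{m-1}/g_m$. Conditioning $\nu$ on containing $p$ gives a $((50R)^2,50/\eta)$-spread measure over $p$, because $(50R)^{j+1}\le(50R)^{2j}$ for $j\ge1$. Apply Lemma~\ref{lem:proj} again, with the subspaces $p$ and $0$. The resulting space is $p^\perp/p$, of even rank $m-1$, and intersection dimensions are preserved. They are even, so the new measures are supported on the same class. These measures are $(50(50R)^2,2500/\eta)$-spread, so Lemma~\ref{lem:opposite} now applies.

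If the original measures are not compatible, then $k\ge\dim(U\cap U')+1$ by parity. We reflect $\cA'$ and apply the compatible case.
\end{proof}

\section*{Proof of the Key Lemma}

Both main theorems follow from the next lemma, which holds in every polar space under the conventions of Section~\ref{sec:prelim}.

\begin{lemma}[Key Lemma]
If $\cF\subseteq\cX$ is $t$-intersecting and $|\cF|\ge q^{-n/4000}M_0$, then there is an isotropic $s$-space $U$ such that $|\cF\setminus\cF_U|\le q^{-n^2/10^9}M_0$.
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:polar}]
Let $\cF\subseteq\cY$ be a $t$-intersecting family with $|\cF|>(1-\delta+q^{-n/4})M$. By~(\ref{eq:M}) we have $|\cF|\ge q^{-7}M_0$, so the key lemma provides an isotropic $s$-space $U$. Put $\cA=\cY_U$. Then $|\cA|\ge|\cF_U|\ge q^{-8}M_0$.

Let $b\in\cY\setminus\cA$. We claim that a proportion at least $\delta-O(q^{-n/3})$ of the members of $\cA$ meet $b$ in dimension less than $t$. It suffices to find $U'$ and $\cB\ni b$, as in Lemma~\ref{lem:derange}, such that this proportion is the same for every member of $\cB$.

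If $\cY=G$, then $\cA$ is a coset $aH$ of a subgroup, and we take $\cB=bH$. This is a canonical family of the same size, so $\cB=\cY_{U'}$ for some isotropic $s$-space $U'\ne U$. Right multiplication by $H$ preserves $\cA$ and all intersection dimensions, and is transitive on $\cB$.

If $\cY=\cX$, take $U'=U\cap b$ and $\cB=\{L\in\cX:L\cap U=U'\}$. By~(\ref{eq:ratios}) and a union bound over the vectors of $U\setminus U'$, this is at least half of $\cX_{U'}$. By Witt's theorem, any member of $\cB$ is the image of $b$ under an isometry that preserves $U$. Such an isometry preserves $\cX$, and hence $\cA$. This proves the claim.

If some such $b$ belonged to $\cF$, we would have
\[
|\cF|\le\bigl(1-\delta+O(q^{-n/3})\bigr)|\cA|+q^{-n^2/10^9}M_0\le\bigl(1-\delta+O(q^{-n/3})\bigr)M,
\]
contrary to our assumption. Hence $\cF\subseteq\cA$.

For the last assertion of the theorems, choose $U$ with $|\cY_U|=M$. We choose $b$ so that the subspace $U'$ above meets $U$ in dimension $s-1$. If $\cY=\cX$, any $b\in\cX$ meeting $U$ in a hyperplane will do. If $\cY=G$, we may assume that $\cY_U=K_W$, where $K$ is $G$ or $\SO(Q)$. We take $b\in K_{W_0}\setminus K_W$ for a hyperplane $W_0$ of $W$. Then $U$ and $U'$ are spanned by the graphs of $1$ and $b$ on $W$, together with the same vector $u$ from Proposition~\ref{prop:lift} for a family of the third kind. So $\dim(U\cap U')=s-1$.

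Lemma~\ref{lem:derange} now gives $|\cH_{U,b}\cap\cY_U|=(1-\delta+O(q^{-n/3}))M$, which is at least $q^{-8}M_0$. By~(\ref{eq:ratios}), any other canonical family shares at most $q^{-n/2}M_0$ members with $\cY_U$. Since $b\notin\cY_U$, the family $\cH_{U,b}$ lies in no canonical family.
\end{proof}

One more lemma is needed for the key lemma. It shows that a single piece inside the densest restriction already determines the base of the canonical family.

\begin{lemma}\label{lem:cover}
Let $E$ be basic, let $\sigma$ be an isometry of $E$, and let $1\le s\le n/10^9$. Suppose that $\cF\subseteq\cX$ satisfies $|\cF|\ge q^{-n/3000}g_{n-s}$ and
\[
\dim(\sigma L\cap L')\ge s\qquad\text{for all }L,L'\in\cF .
\]
If $E$ is hyperbolic, suppose also that these dimensions have the parity of $s-1$. Then there is an isotropic $s$-space $U$ with $\sigma U=U$ and $|\cF\setminus\cF_U|\le\eta g_n$.
\end{lemma}
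\begin{proof}
The image of a piece under $\sigma$ is a piece. By Lemma~\ref{lem:cross} with $k=s-1$, the bases $U,U'$ of any two pieces contained in $\cF$ satisfy
\begin{equation}\label{eq:bases}
\dim(\sigma U\cap U')\ge s .
\end{equation}

Pieces are found as follows. Let $\cF'\subseteq\cF$, and let $T$ be an isotropic subspace with $\dim T\le s$ and $\theta:=|\cF'_T|/|\cL_T|\ge\eta$. Choose an isotropic $U\supseteq T$ that maximizes $R^{-\dim U}|\cF'_U|/|\cL_U|$, and put $j=\dim U-\dim T$. Then
\begin{equation}\label{eq:increment}
\theta R^j\le\frac{|\cF'_U|}{|\cL_U|}\le1 .
\end{equation}
Thus $j\le n/10^5$, and $\cF'_U$ has density at least $\eta$ in $\cL_U$. Together with the maximality of $U$, this shows that $\cF'_U$ is a piece with base $U$.

Apply this with $T=0$, remove the piece, and repeat on what is left for as long as possible. We obtain a partition of $\cF$ into pieces and a remainder of size less than $\eta g_n$. By~(\ref{eq:ratios}),
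\begin{equation}\label{eq:remainder}
\eta g_n\le q^{-n}g_{n-s}.
\end{equation}

Now choose an isotropic $s$-space $T$ that maximizes $\theta=|\cF_T|/|\cL_T|$. By averaging, $\theta\ge|\cF|/g_n\ge\eta$. We therefore obtain a piece in $\cF$ with a base $U\supseteq T$ of dimension $s+j$, where $\theta\le R^{-j}$ by~(\ref{eq:increment}).

By~(\ref{eq:bases}), every piece of the partition lies in $\cF_{T'}$ for some $s$-dimensional subspace $T'$ of $\sigma U$. There are at most $4q^{sj}$ such subspaces, and each satisfies $|\cF_{T'}|\le\theta g_{n-s}$. Hence
\[
q^{-n/3000}\le\frac{|\cF|}{g_{n-s}}\le4\bigl(q^{s-n/1000}\bigr)^j+q^{-n}.
\]
This forces $j=0$, so $\dim U=s$. Taking $U'=U$ in~(\ref{eq:bases}) gives $\sigma U=U$. It follows that every piece of the partition lies in $\cF_U$.
\end{proof}

\begin{proof}[Proof of Key Lemma]
Embed $E$ in the basic space $\hat E$, and put
\[
\hat\cF=\{\hat L\in\hat\cX:\hat L\cap E\in\cF\}.
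\]
By Proposition~\ref{prop:lift} and~(\ref{eq:samedensity}),
\begin{equation}\label{eq:large}
|\hat\cF|\ge\tfrac12q^{-n/4000}\hat g_{\hat n-s}\ge q^{-\hat n/3000}\hat g_{\hat n-s}.
\end{equation}

If an isometry $\sigma$ of $\hat E$ fixes $E$ pointwise, then $\dim(\sigma\hat L\cap\hat L')\ge t\ge s$ for all $\hat L,\hat L'\in\hat\cF$. We choose such a $\sigma$ so that the parity condition of Lemma~\ref{lem:cover} holds. If $\hat E$ is not hyperbolic, take $\sigma=1$. If $E$ is hyperbolic, again take $\sigma=1$, noting that $n\equiv s-1\pmod 2$. If $E$ is parabolic or elliptic, take $\sigma=1$ when $\hat n\equiv s-1\pmod2$, and otherwise take the reflection in a nonzero vector of $E^\perp$. In the parabolic case our convention gives $s=t\equiv\hat n\pmod 2$, so $\sigma$ is the reflection.

Lemma~\ref{lem:cover} gives an isotropic $s$-space $U$ of $\hat E$ with
\[
\sigma U=U\qquad\text{and}\qquad|\hat\cF\setminus\hat\cF_U|\le\hat\eta\,\hat g_{\hat n}.
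\]

We show that $U\subseteq E$. There is nothing to prove if $E$ is basic. Otherwise, it suffices to find an isometry $\rho$ of $\hat E$ that has fixed space exactly $E$ and satisfies $\rho U=U$. Indeed, $(\rho-1)U$ then lies in $U\cap E^\perp$, which is zero because $E^\perp$ is anisotropic.

If $E$ is parabolic, take $\rho=\sigma$. In the remaining cases $\hat E=E\oplus E^\perp$. Let $\rho$ act trivially on $E$. On $E^\perp$, let it act as a scalar of norm one other than $1$ if $E$ is Hermitian, and as a nontrivial rotation if $E$ is elliptic. Then $\rho$ preserves $\hat\cX$ and $\hat\cF$, so all but $2\hat\eta\hat g_{\hat n}$ members of $\hat\cF$ contain $U+\rho U$. If $\rho U\ne U$, then~(\ref{eq:ratios}) and~(\ref{eq:remainder}) give
\[
|\hat\cF|\le\hat g_{\hat n-s-1}+2\hat\eta\,\hat g_{\hat n}\le q^{-\hat n/2}\hat g_{\hat n-s},
\]
which contradicts~(\ref{eq:large}). Hence $\rho U=U$.

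Since $U\subseteq E$, the family $\hat\cF\setminus\hat\cF_U$ is the preimage of $\cF\setminus\cF_U$ under the map of Proposition~\ref{prop:lift}. Using~(\ref{eq:ratios}) once more, we conclude that
\[
|\cF\setminus\cF_U|\le2\hat\eta\,|\cX|\le10\,q^{-n^2/10^8+s(n+1)}M_0\le q^{-n^2/10^9}M_0 .\qedhere
\]
\end{proof}

\end{document}
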